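\documentclass[a4paper,11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BV}{\operatorname{BV}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\norm}[1]{\|#1\|}

\title{The optimal essential spectral radius of Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

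\begin{abstract}
We consider the collision map of an arbitrary finite horizon Sinai billiard and determine how small the essential spectral radius of its transfer operator can be made on a translation invariant Banach space.
The infimum is \(e^{P/2}\), where \(P\) is the pressure of minus twice the logarithm of the unstable Jacobian.
The lower bound comes from the grazing set together with time reversal.
It is approached on a new family of spaces, built from quadratic variation, and so correlations are described by resonances to this precision.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The eigenvalues of a transfer operator describe the correlations of a hyperbolic system only down to the essential spectral radius, and this radius depends on the Banach space.
For \(\cC^\infty\) Anosov diffeomorphisms it can be made arbitrarily small \cite{GL06,BT07}.
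Discontinuities change the picture.
For interval maps which are not Markov, Butterley, Canestrari \& Jain \cite{BCJ} found a lower bound valid on every space whose norm dominates \(L^\infty\), and constructed spaces which show that it is essentially optimal.
Lower bounds were later obtained for piecewise expanding maps of surfaces \cite{BCC} and for spaces on the interval which contain simple discontinuous observables \cite{BS}.

The basic physical example of a hyperbolic system with discontinuities is the Sinai billiard.
Its collision map mixes exponentially \cite{Young}, and Demers \& Zhang \cite{DZ11,DZ13} constructed spaces on which its transfer operator has a spectral gap (see \cite{DL26} for a recent survey).
These works give upper bounds for the essential spectral radius but don't say how far the bounds are from the best possible.
The following is raised at the end of \cite[\S2]{BCJ} and is Question~2 of \cite{BCC}.

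\begin{question}
Is there a lower bound for the essential spectral radius of a Sinai billiard which holds for any useful choice of Banach space?
\end{question}

In Theorem~\ref{thm:lower} we give such a bound, for every finite horizon table and for every space which is invariant under translations and under multiplication by smooth functions.
Theorem~\ref{thm:pressure} identifies the bound as the square root of an exponentiated pressure.
As in dimension one, this leads to a second question.

\begin{question}
Is there a Banach space on which the lower bound is approached?
\end{question}

In Theorem~\ref{thm:custom} we construct such spaces, again for every table and within the same class.
The optimal radius in this class is therefore known exactly.

The square root has a simple origin.
An observable transported for \(n\) steps oscillates across thin strips, of widths \(w_a \approx |DT^n|^{-1}\).
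A discontinuity which is transversal to both the stable and the unstable direction couples the oscillations produced by the past to those produced by the future.
By the Cauchy--Schwarz inequality this coupling, which involves \(2n\) steps, is at most \(\sum_a w_a^2\).
Our norms are designed to record this inequality.
In the other direction, time reversal makes the past and the future mirror images of each other, and so provides a case of equality.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \emph{Sinai billiard table} is obtained by removing from the flat two-torus finitely many disjoint closed convex scatterers, with \(\cC^\infty\) boundaries of strictly positive curvature \(\kappa\).
We suppose throughout that the \emph{horizon is finite}, in the sense that every straight line meets the interior of a scatterer.
We parametrise each scatterer by the angle \(y\) of its normal, so that \(dy=\kappa\,dr\) where \(r\) is arc length, and we write \(\varphi\) for the angle of reflection.
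The phase space \(M\) is then a finite union of copies of \((\mathbb{R}/2\pi\mathbb{Z})\times[-\frac\pi2,\frac\pi2]\), and \(\partial M\) is the set of grazing collisions.
The collision map \(T\) preserves the probability measure \(\mu\) proportional to \(\cos\varphi\,dr\,d\varphi\).
The associated \emph{transfer operator} is
\[
\cL h=h\circ T^{-1}.
\]

For \(v\in\mathbb{R}^2\) the \emph{translation} \(U_v\) is defined by \(U_vh(x)=h(x+v)\) if \(x+v\in M\), and \(U_vh(x)=0\) otherwise.
Let \(\fA\) be the smallest vector space of functions (identified when equal almost everywhere) which contains \(\cC^\infty(M)\) and is invariant under \(\cL\), under translations and under multiplication by \(\cC^\infty(M)\).
We say that a Banach space \(\fB\supseteq\fA\) is \emph{admissible} if,
\begin{enumerate}
\item \(h\mapsto\int h\,d\mu\) extends to a continuous functional on \(\fB\);
\item \(\cL\), and multiplication by each \(\psi\in\cC^\infty(M)\), extend to continuous operators on \(\fB\);
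\item \label{itm:trans} The \(U_v\) extend to operators on \(\fB\) with uniformly bounded norms.
\end{enumerate}
Nothing is assumed about the order of the distributions in \(\fB\), about cones, or about the form of the norm.
We consider the quantities
\[
\Lambda_\infty=\limsup_{n\to\infty}\big\||DT^n|^{-1}\big\|_{L^\infty}^{1/n},\quad
\Lambda_1=\limsup_{n\to\infty}\big\||DT^n|^{-1}\big\|_{L^1(\mu)}^{1/n},
\]
and set
\[
\Lambda=\max\big\{\Lambda_\infty,\ \Lambda_1^{1/2}\big\}.
\]

\begin{theorem}\label{thm:lower}
For every finite horizon Sinai billiard and every admissible Banach space \(\fB\), the essential spectral radius of \(\cL:\fB\to\fB\) is at least \(\Lambda\).
\end{theorem}

\noindent
This is proved in Section~\ref{sec:lower}.

Let \(h_\mu\) be the entropy of \(\mu\), which equals its positive Lyapunov exponent.
Let \(\tau_{\min}\) be the shortest free flight and let \(\lambda=(1+2\kappa_{\min}\tau_{\min})^{-1}\).
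Jensen's inequality and uniform hyperbolicity give
\[
0<e^{-h_\mu/2}\le\Lambda\le\lambda^{1/2}<1.
\]
The term \(\Lambda_\infty\) is the analogue of Keller's value for interval maps on \(\BV\) \cite{Keller84}.
The two terms combine into a single pressure.
Let \(\cM_n\) denote the set of connected components of \(M\setminus\bigcup_{j=0}^nT^{-j}\partial M\).

\begin{theorem}\label{thm:pressure}
For every finite horizon Sinai billiard,
\[
\Lambda^2=\lim_{n\to\infty}\Big(\sum_{a\in\cM_n}\sup_a|DT^n|^{-2}\Big)^{1/n}.
\]
\end{theorem}

\noindent
The proof is in Section~\ref{sec:background} and relies on a lemma proved in Section~\ref{sec:long}.
The logarithm of the right hand side is the pressure \(P\) of the abstract.
Sums of this type were studied by Baladi \& Demers \cite{BD22}, for exponents below a threshold which depends on the table.
No such restriction is needed here.

\begin{theorem}\label{thm:custom}
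For every finite horizon Sinai billiard and every \(\rho>\Lambda\) there exists an admissible Banach space \(\fB\) of distributions on which the essential spectral radius of \(\cL\) is at most \(\rho\).
Consequently \(\Lambda\) is the infimum of the essential spectral radius over all admissible spaces.
\end{theorem}

\noindent
The spaces are constructed in Section~\ref{sec:custom}, and the estimates behind the construction are proved in Section~\ref{sec:distort}.
The following consequence makes no reference to a Banach space.

\begin{corollary}
For every \(\rho>\Lambda\) there are finitely many \(\lambda_j\in\mathbb{C}\) such that, for all \(f,g\in\cC^1(M)\),
\[
\int f\cdot g\circ T^n\,d\mu=\sum_j\lambda_j^n\,p_{j,f,g}(n)+O\big(\rho^n\norm{f}_{\cC^1}\norm{g}_{\cC^1}\big),
\]
where the \(p_{j,f,g}\) are polynomials whose coefficients are bilinear in \(f,g\).
\end{corollary}

The bounds in \cite{DZ11,DZ13} involve \(\lambda\) raised to H\"older exponents which the homogeneity strips limit to at most \(\frac13\).
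The exponent \(\frac12\) was obtained by Baladi \& Gou\"ezel \cite{BG09} for piecewise linear maps with a single hyperbolic matrix, using spaces which are not suited to the unbounded derivative of a billiard.

\begin{remark}[Translations]
For an Anosov diffeomorphism of the torus which preserves constant cones, anisotropic Sobolev spaces defined by Fourier multipliers (cf.\ \cite{FRS}) satisfy the three conditions above and give an arbitrarily small essential spectral radius.
The difference for billiards is the grazing set \(\partial M\).
Translations carry it into the interior, so an admissible space has to allow a jump along any line \(\varphi=\text{const}\).
\end{remark}

\begin{remark}[Other spaces]
Theorem~\ref{thm:lower} makes no claim about spaces which fail assumption~(\ref{itm:trans}), and we do not claim that \(\Lambda\) limits the precision of the Corollary for \(\cC^\infty\) observables.
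For spaces which instead control integrals along stable manifolds, such as those of \cite{DZ11}, Proposition~\ref{prop:curves} gives the weaker lower bound \(e^{-h_\mu}\).
\end{remark}

\begin{remark}[Origin of the methods]
The division of the norm into a weak part and two strong parts is due to Demers \& Liverani \cite{DL08}, and the logarithmic modulus is taken from \cite{BD20}.
The comparison of long and short pieces in Section~\ref{sec:long} follows \cite{BD20,BD22}.
Generalised variation was used for interval maps by Keller \cite{Keller85}.
Following the unmatched pieces of two nearby curves is familiar from \cite{CD}.
Translation invariance as a hypothesis, and the choice of a test function by counting dimensions, appear for interval maps in \cite{BS}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background on billiards}\label{sec:background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

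The involution \(\cI(y,\varphi)=(y,-\varphi)\) preserves \(\mu\) and satisfies \(T^{-1}=\cI T\cI\).
The map \(h\mapsto h\circ\cI\) conjugates \(\cL\) to
\[
\cK g=g\circ T
\]
and conjugates translations to translations.
It therefore suffices to prove the theorems for \(\cK\), and from now on \(\fA\) and admissibility refer to \(\cK\).
The letter \(C\) denotes constants which don't depend on the number of iterates.

\subsection{Unstable curves}
Let \(\theta=y+\varphi\), the direction of the outgoing velocity, and let \(c=\kappa^{-1}\cos\varphi\).
Then \(d\mu\) is proportional to \(c\,dy\,d\varphi\).
Lengths are measured with \(|dy|+|d\varphi|\).
A curve is \emph{increasing} if \(y\) and \(\varphi\) are weakly monotone along it in the same sense, and \emph{decreasing} if they are so in opposite senses.
It is \emph{horizontal} if \(\varphi\) is constant and \emph{vertical} if \(y\) is constant.
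On an increasing curve the length element is \(|d\theta|\), and we call \(z=dy/d\theta\in[0,1]\) the \emph{slope}.

A subscript \(1\) refers to the next collision and \(\tau\) is the length of the flight.
The formula for \(DT\) \cite[\S2.11]{CM} reads
\begin{equation}\label{eq:DT}
c_1\,dy_1=-(c\,dy+\tau\,d\theta),\qquad d\theta_1=2\,dy_1-d\theta.
\end{equation}
For a vector of slope \(z\) let \(\sigma=\tau+cz\). Then
\begin{equation}\label{eq:A}
A:=\frac{d\theta}{d\theta_1}=-\frac{c_1}{2\sigma+c_1},\qquad z_1=\frac{1+A}{2}.
\end{equation}
With \(z_0=(1-\lambda)/2\), it follows that
\begin{equation}\label{eq:contract}
|A|\le\lambda,\qquad z_0\le z_1\le\tfrac12,\qquad
\Big|\frac{\partial\log z_1}{\partial\log z}\Big|=|A|\,\frac{cz}{\sigma}\le\lambda.
\end{equation}
Let \(A_0,A_1,\dots\) be the successive factors along an orbit and let \(\eta\ge0\).
By \eqref{eq:contract}, changing the initial slope changes \(\prod_{j<n}\max(|A_j|,\eta)\) only by a bounded factor.
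In particular \(\prod_{j<n}|A_j|\) is comparable to \(|DT^n|^{-1}\).

An \emph{unstable curve} is a smooth graph \(y=Y(\theta)\) in \(M\) with slope in \([z_0,\frac12]\) such that \(\zeta=\log Y'\) satisfies \(|\zeta'|\le K_1\) and \(|\zeta''|\le K_2\).
Its length is at most \(2\pi\).
The point of these coordinates is that the class is invariant under translations as well as under \(T\).

\begin{lemma}\label{lem:invariant}
For suitable \(K_1,K_2\), the map \(T\) sends any unstable curve on which it is smooth to an unstable curve.
The same holds for horizontal segments, vertical segments and segments on which \(\theta\) is constant.
\end{lemma}

\begin{proof}
By \eqref{eq:A}, \(\zeta_1\) is a smooth function of \((x,x_1,\zeta)\), up to and including grazing collisions.
So are the derivatives of \(x\) and \(x_1\) with respect to \(\theta_1\).
By the chain rule and \eqref{eq:contract},
\[
|\zeta_1'|\le C+\lambda|\zeta'|,\qquad |\zeta_1''|\le C(1+|\zeta'|)^2+\lambda^2|\zeta''|.
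\]
We choose first \(K_1\) and then \(K_2\) large.
For the segments, \(z_1\) is a smooth function of \((x,x_1)\) alone, and it equals \(\frac12\) when \(\theta\) is constant.
\end{proof}

\subsection{Cylinders}
Let \(S_0=\partial M\) and \(S_{\pm1}=T^{\mp1}S_0\).
We lift \(y\) to \(\mathbb{R}\) and call the components of the complement of \(S_0\cup S_1\) \emph{cells}.
They are bounded and there are finitely many up to deck translations.
An \emph{\(n\)-cylinder} is a non-empty set \(\bigcap_{j<n}T^{-j}e_j\), where the \(e_j\) are cells.
Cylinders are counted up to deck translations.
A bounded set meets a bounded number of translates of each, and this number is absorbed in the constants.
Cylinders are connected (see Lemma~\ref{lem:refined}), so they are the lifts of the elements of \(\cM_n\).
We use the following standard facts.
\begin{itemize}
\item[(B1)] The set \(S_1\) is a finite union of smooth decreasing curves, and each continues within \(S_1\) to a decreasing curve joining the two boundary lines \cite[Chapter~4]{CM}.
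Hence an increasing curve meets each \(n\)-cylinder \(a\) in a connected set and, by time reversal, a decreasing curve meets \(T^na\) in a connected set.
The curves in \(S_1\), and all preimages of horizontal lines, satisfy \(-C\le d\varphi/dy<-1\) in the interior of \(M\).
\item[(B2)] There is \(C_*\ge100\) such that \(|Tx-Tx'|^2\le C_*|x-x'|\) whenever \(x,x'\) lie in the same cell \cite[Chapter~4]{CM}.
\item[(B3)] There is \(K\) such that, for each \(N\), every set of sufficiently small diameter meets at most \(KN\) of the \(N\)-cylinders \(a\) and at most \(KN\) of the sets \(T^Na\).
This is Bunimovich's linear complexity bound (see \cite[\S8]{Chernov01} or \cite[\S5]{BD20}).
\end{itemize}

For \(\eta\ge0\) and an \(n\)-cylinder \(a\) let
\begin{equation}\label{eq:weight}
w_a=\sup\prod_{j<n}\max(|A_j|,\eta),\qquad Z_n^\eta=\sum_aw_a^2,
\end{equation}
where the supremum is over the points of \(a\) and all initial slopes.
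We have \(Z^\eta_{n+k}\le CZ^\eta_nZ^\eta_k\) with \(C\) independent of \(\eta\).
Therefore
\[
\rho_\eta:=\lim_{n\to\infty}(Z_n^\eta)^{1/2n}=\inf_n\,(CZ^\eta_n)^{1/2n}
\]
exists and decreases to \(\rho_0\) as \(\eta\to0\).
Theorem~\ref{thm:pressure} states that \(\rho_0=\Lambda\).

\begin{lemma}\label{lem:long}
Suppose that \(\rho_0>\Lambda_\infty\) and let \(\epsilon>0\).
There are \(\delta>0\) and infinitely many \(n\) for which the following holds.
For each \(y\) there is a family \(\cJ_n(y)\) of disjoint segments \(J\subset\{y\}\times\{\cos\varphi\ge\delta\}\) such that \(T^n\) is smooth on \(J\),
\[
|T^nJ|\ge\delta,\qquad \sup_J|DT^n|\le e^{\epsilon n}\inf_J|DT^n|,
\]
and
\[
\int\sum_{J\in\cJ_n(y)}|J|^2\,dy\ge e^{-\epsilon n}\rho_0^{2n}.
\]
\end{lemma}

\noindent
The above lemma is proved in Section~\ref{sec:long}.

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
Take \(\eta=0\). Clearly \(\Lambda_\infty\le\rho_0\).
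The vertical slices of a cylinder \(a\) have length at most \(2\pi w_a\), so \(\mu(a)\le Cw_a\) and \(\Lambda_1\le\rho_0^2\).
Suppose that \(\rho_0>\Lambda_\infty\).
On each \(J\in\cJ_n(y)\) we have \(|DT^n|^{-1}\ge C^{-1}e^{-\epsilon n}|J|\), because \(|T^nJ|\le2\pi\).
Integrating over these segments gives \(\Lambda_1\ge e^{-2\epsilon}\rho_0^2\), for every \(\epsilon>0\).
In both cases \(\rho_0=\Lambda\).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower bound}\label{sec:lower}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let \(\fB\) be admissible and let \(\rho\) exceed the essential spectral radius of \(\cK\) on \(\fB\).
We must show that \(\rho\ge\Lambda\), and we may suppose that \(\rho<1\).
There are a spectral projection \(\Pi\), of finite rank \(d\), and a polynomial \(p\) with \(p(0)=1\) and \(p(\cK)\Pi=0\), such that
\begin{equation}\label{eq:gap}
\norm{\cK^n(1-\Pi)}\le C\rho^n,\qquad\norm{\cK^np(\cK)}\le C\rho^n.
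\end{equation}
For an interval \(J\subset[-\frac\pi2,\frac\pi2]\) we write \(\one_J\) for the indicator function of \(\{\varphi\in J\}\).

\begin{lemma}\label{lem:cut}
Multiplication by \(\one_J\) is bounded on \(\fB\), uniformly in \(J\).
\end{lemma}

\begin{proof}
The operator \(U_vU_{-v}\) is multiplication by the indicator function of \(\{x:x+v\in M\}\).
Every \(\one_J\) is a product of two of these.
\end{proof}

\begin{lemma}\label{lem:test}
For each \(\delta>0\) there are \(\delta'>0\) and \(f\in\cC^\infty(M)\), depending only on \(y\), such that,
\begin{enumerate}
\item \(\Pi f=0\), and \(\int(\Pi g)\bar f\,d\mu=0\) for all \(g\in\fB\);
\item Every curve of length at least \(\delta\) with slope in \([z_0,\frac12]\) contains an arc of length \(\delta'\) on which \(f\) is a constant of modulus one.
\end{enumerate}
\end{lemma}

\begin{proof}
Take \(2d+1\) smooth functions of \(y\) with disjoint supports and a common period less than \(z_0\delta/2\), each equal to \(1\) on some interval.
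The first statement amounts to \(2d\) linear conditions, so a non-zero linear combination satisfies it.
We normalise it so that the largest coefficient has modulus one.
A curve as in the second statement covers two periods in \(y\).
\end{proof}

The next lemma is the heart of the lower bound.
Time reversal turns a correlation into an integral of squares, in which nothing can cancel.

\begin{lemma}\label{lem:mirror}
Let \(f\) be as in Lemma~\ref{lem:test} and let \(h=\cK^nf\).
For every interval \(J\subset[-\frac\pi2,\frac\pi2]\),
\[
\int\Big|\int_Jc\,h\,d\varphi\Big|^2dy\le C|J|\,\rho^{2n}.
\]
\end{lemma}

\begin{proof}
Since \(f\circ\cI=f\), we have \(h\circ\cI=f\circ T^{-n}\).
By \eqref{eq:gap} and the choice of \(f\), for every \(G\in\fA\),
\[
\Big|\int G\cdot\overline{h\circ\cI}\,d\mu\Big|=\Big|\int(\cK^nG)\,\bar f\,d\mu\Big|\le C\rho^n\norm{G}.
\]
For \(t\in\mathbb{R}\) let \(J_t=J\cap(t-J)\) and \(G=U_{(0,t)}(\one_{J_t}\,c\,h)\).
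By Lemma~\ref{lem:cut}, \(\norm{G}\le C\norm{h}\le C\rho^n\).
Since \(c\) is even in \(\varphi\), the above inequality becomes
\[
\Big|\int\!\!\int_{J_t}(ch)(y,\varphi)\;\overline{(ch)(y,t-\varphi)}\,d\varphi\,dy\Big|\le C\rho^{2n}.
\]
The integral over \(t\) of the expression inside the modulus is the quantity in the statement.
The set \(J_t\) is empty unless \(t\) lies in an interval of length \(2|J|\).
\end{proof}

\begin{lemma}\label{lem:lower1}
If \(\rho_0>\Lambda_\infty\) then \(\rho\ge\rho_0\).
\end{lemma}

\begin{proof}
Fix \(\epsilon>0\).
Take \(\delta\) and \(n\) from Lemma~\ref{lem:long}, and \(f\) from Lemma~\ref{lem:test}.
Each \(J\in\cJ_n(y)\) contains a segment of length at least \(C^{-1}e^{-\epsilon n}|J|\) on which \(h=\cK^nf\) is a constant of modulus one.
That segment contains a dyadic subinterval \(I_J\) of \([-\frac\pi2,\frac\pi2]\) of at least a quarter of its length.
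As \(\cos\varphi\ge\delta\) on \(J\), we have \(|I_J|\le C|\int_{I_J}ch\,d\varphi|\).

Summing Lemma~\ref{lem:mirror} over all dyadic intervals of one length, we see that the \(I_J\) of that length contribute at most \(C\rho^{2n}\) to \(\int\sum_J|I_J|^2dy\).
Those shorter than \(\rho^{2n}\) contribute at most \(C\rho^{2n}\) altogether, because they are disjoint.
There are \(O(n)\) other lengths.
Hence \(e^{-3\epsilon n}\rho_0^{2n}\le Cn\rho^{2n}\) for infinitely many \(n\), and \(\epsilon\) is arbitrary.
\end{proof}

The other term in \(\Lambda\) is due to single orbits, whose cylinders may be extremely thin.
We therefore need an argument which works at arbitrarily small scales.

\begin{lemma}\label{lem:transport}
There is \(C>0\) with the following property.
Given interior points \(x,x'\in M\) and a sufficiently small \(\delta>0\), there is an operator on \(\fB\), of norm at most \(C\), which is given on \(\fA\) by \(Eg=\one_P\cdot g\circ F\), where
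\[
B(x',\delta/C)\subset P\subset B(x',C\delta),\qquad F(P)\subset B(x,C\delta).
\]
\end{lemma}

\begin{proof}
For each ordered pair of components of \(M\), fix a point \(x_*\) in the first and \(k\ge1\) such that \(T^k\) is smooth near \(x_*\) and \(T^kx_*\) lies in the second.
Such points exist since \(T\) is ergodic.
As \(DT^k\) doesn't preserve the horizontal direction, \(w\mapsto(\varphi(w),\varphi(T^kw))\) is a chart near \(x_*\).
Fix a smooth \(\chi\), supported in this chart and equal to \(1\) near \(x_*\).
Let \(J,J'\) be the \(\delta\)-neighbourhoods of \(\varphi(x_*)\) and \(\varphi(T^kx_*)\).
By Lemma~\ref{lem:cut}, the operator \(g\mapsto\one_J\,\chi\,\cK^k(\one_{J'}g)\) is bounded uniformly in \(\delta\).
It has the required form for \(x'=x_*\) and \(x=T^kx_*\).
For other points we compose it on both sides with translations.
\end{proof}

\begin{lemma}\label{lem:lower2}
\(\rho\ge\Lambda_\infty\).
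\end{lemma}

\begin{proof}
Fix \(n\) and a non-periodic point \(x\) whose orbit never meets \(S_0\).
Take \(E\) from Lemma~\ref{lem:transport} with \(x'=T^nx\), and let \(\Delta=B(x,C\delta)\) be the ball which contains \(F(P)\).
For bounded \(g\), let \(Gg\) be the pointwise average of \(U_v\cK^np(\cK)Eg\) over \(|v|\le2C\delta\).

If \(\delta\) is small and \(w\in\Delta\), then \(T^{n+i}(w+v)\notin P\) for \(1\le i\le\deg p\).
So only the constant term of \(p\) contributes, and \(Gg(w)\) is the average of
\[
\one_P\big(T^n(w+v)\big)\;g\big(FT^n(w+v)\big).
\]
Thus \(G\) acts as a positive operator on functions on \(\Delta\).
The matrix \(D_xT^n\) contracts some direction, so for small \(\delta\) the area of \(\Delta\cap T^{-n}P\) is at least \(C^{-1}\delta^2|D_xT^n|^{-1}\).
Consequently, with a constant independent of \(x\) and \(n\),
\[
G^k1\ge(C|D_xT^n|)^{-k}\quad\text{on \(\Delta\), for all \(k\).}
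\]
On the other hand, by \eqref{eq:gap}, \(G^k1\) is an average of elements of \(\fA\) of norm at most \((C\rho^n)^k\norm{1}\).
We integrate against a smooth non-negative bump supported in \(\Delta\), take \(k\)th roots and let \(k\to\infty\).
This gives \(|D_xT^n|^{-1}\le C\rho^n\) for almost every \(x\).
\end{proof}

Since \(\Lambda=\rho_0\ge\Lambda_\infty\), Lemmas~\ref{lem:lower1} and~\ref{lem:lower2} prove Theorem~\ref{thm:lower}.
We end the section with the simpler bound mentioned earlier.

\begin{proposition}\label{prop:curves}
Suppose that \(\cL\) extends continuously to a Banach space which contains \(\bigcup_n\cL^n\cC^\infty(M)\).
Suppose that \(|\int_Wh|\le C\norm{h}\) for all \(h\) in this union and all arcs \(W\) of homogeneous local stable manifolds (see \cite[Chapter~5]{CM}).
Then the essential spectral radius is at least \(e^{-h_\mu}\).
\end{proposition}

\begin{proof}
We reverse time and take \(\rho,\Pi\) as above.
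Choose \(\delta\) such that the points whose homogeneous unstable manifold is longer than \(\delta\) form a set of positive measure.
Take \(f\) as in Lemma~\ref{lem:test}, requiring in the first statement only \(\Pi f=0\).
For typical \(x\) and infinitely many \(n\), the homogeneous unstable manifold of \(T^nx\) contains an arc of length \(\delta'\) on which \(f\) is a constant of modulus one.
By bounded distortion its preimage \(W\) under \(T^n\) has length \(e^{-nh_\mu+o(n)}\).
Finally \(|W|=|\int_W\cK^nf|\le C\rho^n\).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Custom Banach space}\label{sec:custom}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix \(\Lambda<\rho_1<\rho<1\).
By Theorem~\ref{thm:pressure} we can fix \(\eta>0\) with \(\rho_\eta<\rho_1\).
In this section and the next, the weights \eqref{eq:weight} are taken with this \(\eta\).
Fix \(\beta>0\) with \(2^\beta\rho_1<\rho\) and let
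\[
m(t)=\big(\log(C_*/t)\big)^{-\beta}.
\]
By (B2), for a monotone curve \(W\) contained in an \(n\)-cylinder and with monotone image,
\begin{equation}\label{eq:modulus}
m(|T^nW|)\le2^{\beta n}\,m(|W|).
\end{equation}

We treat all the operators at once.
A \emph{step} is either a \emph{collision} \(g\mapsto g\circ T\), or a \emph{shift} \(g\mapsto\psi\,U_vg\) with \(\norm{\psi}_{\cC^2}\le1\).
A collision moves a point \(x\) to \(Tx\).
A shift moves it to \(x+v\), and discards it if it leaves \(M\).

Let \(\omega\) be a sequence of \(k=n+l\) steps, consisting of \(n\) collisions and \(l\) shifts.
We write
\[
X\preceq X'\quad\text{to mean}\quad X\le C^{l+1}(k+1)^C X'.
\]
The \emph{cylinders} of \(\omega\) are the sets of points which are never discarded and which visit prescribed cells at the collisions.
They have the connectedness properties in (B1).
Their weights \(w_a\) are defined by \eqref{eq:weight}, with the product taken over the collisions.
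Splitting \(\omega\) into runs of consecutive collisions gives
\begin{equation}\label{eq:Z}
\sum_aw_a^2\preceq\rho_1^{2n}.
\end{equation}

Each \(g\in\fA\) is a finite sum of functions which are uniformly continuous on the cylinders of some \(\omega\) and zero elsewhere.
Its discontinuities lie on finitely many horizontal lines and strictly decreasing curves.
So \(g\) can be integrated along any unstable curve, and its one-sided limits can be integrated along any horizontal segment.

\subsection{The Banach space}
For \(g\in\fA\) let
\[
|g|_w=\sup_W\Big|\int_Wg\,d\theta\Big|,\qquad
\norm{g}_s=\sup\Big(\sum_i\frac{|\int_{W_i}g\,d\theta|^2}{m(|W_i|)^2}\Big)^{1/2}.
\]
The first supremum is over unstable curves.
The second is over finite families of disjoint arcs \(W_i\) of a single curve, which is either unstable or horizontal of length at most \(2\pi\).
On a horizontal curve we may use either one-sided limit.
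Thus \(\norm{g}_s\) is a quadratic variation of the primitive of \(g\).
Clearly \(|g|_w\le C\norm{g}_s\le C\norm{g}_{L^\infty}\).

Let \(\norm{b}_{\BV}\) be the sum of the supremum and the variation of \(b\).
Integration by parts gives
\begin{equation}\label{eq:parts}
\Big|\int_Wg\,b\,d\theta\Big|\le\norm{b}_{\BV}\sup_{W'\subset W}\Big|\int_{W'}g\,d\theta\Big|.
\end{equation}
Consequently, for arcs \(W_i\) as above and functions \(b_i\) on them,
\begin{equation}\label{eq:CS}
\sum_i\Big|\int_{W_i}g\,b_i\,d\theta\Big|\le\max_im(|W_i|)\,\Big(\sum_i\norm{b_i}_{\BV}^2\Big)^{1/2}\norm{g}_s.
\end{equation}

The remaining part of the norm compares nearby curves.
A \emph{band of width \(t\)} is a smooth function \(Y\) on a rectangle \([\theta_-,\theta_+]\times[0,1]\) such that each \emph{leaf} \(y=Y(\cdot,s)\) is an unstable curve, and \(u=\partial_sY\) satisfies
\[
u\ge t/2,\qquad|u|,\ |\partial_\theta u|,\ |\partial_\theta^2u|\le2t.
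\]
We only consider \(t\) small enough that the band is embedded in \(M\).

Fix a band, a sequence \(\omega\) and a cylinder \(a\) of \(\omega\).
Each leaf meets \(a\) in an arc, whose image is an unstable curve.
We write these images as \(y=Y_a(\theta,s)\), for \((\theta,s)\) in a region \(\Omega_a\), which carries the orientation transported from the rectangle.
Let \(b_a(\theta,s)\) be the product along the orbit of the factors \(A\) at the collisions, computed with the slope of the leaf, and of the factors \(\psi\) at the shifts.
We define
\[
D_{\Omega,b}(g)=\int_{\partial\Omega}g\,b\,d\theta-\int_\Omega g\;d(b\,d\theta),\qquad
D_\omega(g)=\sum_aD_{\Omega_a,b_a}(g).
\]
Here \(g\) is evaluated at the point of \(M\) corresponding to \((\theta,s)\), and on \(\partial\Omega\) we take the limit from inside.
If \(\omega\) is empty then \(D_\omega(g)\) is the difference between the integrals of \(g\) over the two extreme leaves.
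In general it is what remains of this difference after the steps of \(\omega\), when the unmatched parts are removed at each step.

\begin{lemma}\label{lem:distort}
The following hold uniformly over all bands, \(t\) being the width.
\begin{enumerate}
\item If \(W\) is unstable or horizontal and \(a\) is an \(N\)-cylinder, then \(\prod_{j<N}A_j\), as a function on \(T^N(W\cap a)\), has \(\BV\) norm at most \(CN^Cw_a\).
\item If \(g\in\cC^\infty(M)\) then \(|D_\omega(g)|\preceq t\,\rho_1^{2n}\norm{g}_{\cC^1}\).
\item If \(\omega'\) consists of \(\omega\) followed by a step \(\cO\), then for all \(g\in\fA\),
\[
|D_\omega(\cO g)-D_{\omega'}(g)|\preceq2^{\beta k}\rho_1^n\,m(t)\,\norm{g}_s.
\]
\end{enumerate}
\end{lemma}

\noindent
The above lemma is proved in Section~\ref{sec:distort}.
Since \(2^\beta\rho_1<\rho\), we can fix \(C_1\) so large that the factor \(C^{l+1}(k+1)^C2^{\beta k}\rho_1^n\), for the constant \(C\) in this lemma, is bounded by a constant multiple of \(\rho^nC_1^l\).
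We define
\[
\norm{g}_u=\sup\frac{|D_\omega(g)|}{m(t)\,\rho^n\,C_1^l},
\]
the supremum being over all bands and all sequences \(\omega\).
The space \(\fB\) is the completion of \(\fA\) in the norm \(\norm{g}=\norm{g}_s+\norm{g}_u\).
We show next that this norm is finite.

\subsection{Lasota--Yorke inequality}

\begin{lemma}\label{lem:LYs}
For each \(N\ge1\) there is \(C_N\) such that, for all \(g\in\fA\),
\[
\norm{\cK^Ng}_s\le CN^C(2^\beta\rho_1)^N\norm{g}_s+C_N|g|_w.
\]
Moreover \(\norm{\cO g}_s\le C\norm{g}_s\) for every step \(\cO\).
\end{lemma}

\begin{proof}
Let \(W_i\) be disjoint arcs of a curve \(W\).
By Lemma~\ref{lem:distort} and \eqref{eq:parts}, there are arcs \(W_{i,a}\subset T^N(W_i\cap a)\) such that
\[
\Big|\int_{W_i}\cK^Ng\,d\theta\Big|\le CN^C\sum_aw_a\Big|\int_{W_{i,a}}g\,d\theta\Big|.
\]
Let \(\delta\) be the diameter given by (B3).
At most \(2\pi/\delta\) of the \(W_i\) have length at least \(\delta\), and they contribute at most \(C_N|g|_w\).
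For each of the others the sum has at most \(KN\) terms.
By Cauchy--Schwarz and \eqref{eq:modulus}, the square of their contribution is at most
\[
CN^C\,2^{2\beta N}\sum_aw_a^2\sum_i\frac{|\int_{W_{i,a}}g\,d\theta|^2}{m(|W_{i,a}|)^2}.
\]
For fixed \(a\), the \(W_{i,a}\) are disjoint arcs of the single unstable curve \(T^N(W\cap a)\).
So the inner sum is at most \(\norm{g}_s^2\), and the inequality follows from \eqref{eq:Z}.

The case \(N=1\) gives the last statement for a collision.
For a shift it follows from \eqref{eq:parts}, since the class of curves is invariant under translations.
\end{proof}

\begin{lemma}\label{lem:LYu}
For all \(g\in\fA\) and every shift \(\cO\),
\[
\norm{\cK g}_u\le\rho\norm{g}_u+C\norm{g}_s,\qquad\norm{\cO g}_u\le C_1\norm{g}_u+C\norm{g}_s.
\]
If \(g\in\cC^\infty(M)\) then \(\norm{g}\le C\norm{g}_{\cC^1}\).
\end{lemma}

\begin{proof}
Appending a collision to \(\omega\) multiplies the denominator in \(\norm{\cdot}_u\) by \(\rho\), and appending a shift multiplies it by \(C_1\).
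The statements therefore follow from the last two parts of Lemma~\ref{lem:distort} and the choice of \(C_1\).
\end{proof}

These two lemmas show that the norm is finite on \(\fA\) and that the steps are uniformly bounded on \(\fB\).
Foliating \(M\) by segments of slope \(\frac12\) and using \eqref{eq:parts} gives
\begin{equation}\label{eq:pairing}
\Big|\int fg\,d\mu\Big|\le C\norm{f}_{\cC^1}|g|_w.
\end{equation}
Hence \(\fB\) is admissible.

\subsection{Essential spectral radius}

\begin{lemma}\label{lem:compact}
For each small \(t>0\) there are finitely many unstable curves \(W_i\) such that, for all \(g\in\fB\),
\[
|g|_w\le\max_i\Big|\int_{W_i}g\,d\theta\Big|+Cm(t)\norm{g}.
\]
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem there is a finite family such that every unstable curve \(W\) is close to a member \(\tilde W\) in the following sense.
The end points of their \(\theta\)-intervals differ by at most \(t^2\) and, on the common interval,
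\[
|Y-\tilde Y|+|\zeta-\tilde\zeta|+|\zeta'-\tilde\zeta'|\le t^2.
\]
We shorten the common interval by \(10t\) at each end, so that both curves stay at distance \(5t\) from \(\partial M\).
This changes the two integrals by at most \(Cm(t)\norm{g}_s\), and finishes the comparison if nothing is left.
Otherwise let \(\theta_-\) be the left end point.
The function
\[
(\theta,s)\mapsto(1-s)Y(\theta_-)+s\big(\tilde Y(\theta_-)+t\big)+\int_{\theta_-}^\theta e^{(1-s)\zeta+s\tilde\zeta}
\]
is a band of width \(t\) joining \(Y\) to \(\tilde Y+t\).
The function \(\tilde Y+st\) is a band joining \(\tilde Y\) to the same curve.
So the integrals over the two shortened curves differ by at most \(2m(t)\norm{g}_u\).
\end{proof}

\begin{lemma}
The essential spectral radius of \(\cK\) on \(\fB\) is at most \(\rho\).
\end{lemma}

\begin{proof}
For large \(N\), Lemmas~\ref{lem:LYs} and~\ref{lem:LYu} give
\[
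\norm{\cK^Ng}_s\le\rho^N\norm{g}_s+C_N|g|_w,\qquad\norm{\cK^Ng}_u\le\rho^N\norm{g}_u+C_N\norm{g}_s.
\]
Consider the equivalent norm \(\norm{g}'=\norm{g}_s+\rho^NC_N^{-1}\norm{g}_u\).
By Lemma~\ref{lem:compact} with \(t\) small,
\[
\norm{\cK^Ng}'\le3\rho^N\norm{g}'+C_N\max_i\Big|\int_{W_i}g\,d\theta\Big|.
\]
The last term involves finitely many continuous functionals.
So the image under \(\cK^N\) of the unit ball is covered by finitely many sets of diameter at most \(7\rho^N\).
By Nussbaum's formula \cite{Nussbaum}, the essential spectral radius of \(\cK\) is at most \(7^{1/N}\rho\).
We let \(N\to\infty\).
\end{proof}

It remains to check that \(\fB\) is a space of distributions.
Suppose that \(g\in\fB\) vanishes against all smooth test functions supported in the interior of \(M\).
By the proof of Lemma~\ref{lem:compact}, the integral of \(g\) over an unstable curve varies continuously when the curve is shortened or translated.
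It is therefore a limit of pairings with such test functions, and is zero.
The integral over a horizontal segment, as a function of the height, is a uniform limit of piecewise continuous functions and vanishes almost everywhere.
So its one-sided limits vanish.
Each \(D_\omega\) is a superposition of integrals over these two kinds of curves with densities of bounded variation, and so vanishes by \eqref{eq:parts}.
Hence \(\norm{g}=0\).

This completes the proof of Theorem~\ref{thm:custom}.
The Corollary follows from the spectral decomposition of \(\cK\), on a space constructed for a slightly smaller value of \(\rho\), together with \eqref{eq:pairing} and the bound \(\norm{g}\le C\norm{g}_{\cC^1}\).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Distortion}\label{sec:distort}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Lemma~\ref{lem:distort}.
No homogeneity strips are needed.
This is because the quantities in \eqref{eq:A} are smooth up to the grazing collisions, and we only estimate them in absolute terms.
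We repeatedly use the following consequence of the Leibniz rule.

\begin{lemma}\label{lem:product}
Let \(f=\prod_if_i\) be a product of at most \(C(k+1)\) functions on an interval, and suppose that \(\prod_i\max(|f_i|,\eta)\le w\) everywhere.
If each factor has \(\cC^2\) norm at most \(C(k+1)\) then \(\norm{f}_{\cC^2}\preceq w\).
The same holds with \(\BV\) in place of \(\cC^2\).
\end{lemma}

\begin{proof}
Omitting one or two factors leaves a product bounded by \(\eta^{-2}w\).
\end{proof}

\subsection{Leaves}
Consider a collision applied to a family of leaves \(Y(\theta,s)\), with image \(Y_1(\theta_1,s)\).
Let \(\theta=H(\theta_1,s)\) be the inverse branch, and let \(u=\partial_sY\), \(u_1=\partial_sY_1\).
By \eqref{eq:DT}, \(\theta+\theta_1-2y_1\) is constant on a cell.
Together with the first equation in \eqref{eq:DT} this gives
\begin{equation}\label{eq:family}
\partial_{\theta_1}H=A,\qquad\partial_sH=2u_1,\qquad u_1=B\cdot u\circ H,\qquad B=-\frac{c}{2\sigma+c_1}.
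\end{equation}
Over a run of \(q\) consecutive collisions,
\begin{equation}\label{eq:run}
\prod_{j<q}B_j=-\frac{c_0}{2\sigma_{q-1}+c_q}\prod_{j<q-1}A_j.
\end{equation}
A shift doesn't change \(u\) or the slope.

\begin{lemma}\label{lem:leaves}
Along each leaf, \(\norm{b_a}_{\cC^2}\preceq w_a\) and \(\norm{\partial_sY_a}_{\cC^2}\preceq t\,w_a\).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:invariant}, each of the factors \(A_j\), \(\psi\), \(c_j\) and \((2\sigma_j+c_{j+1})^{-1}\) has bounded \(\cC^2\) norm as a function of \(\theta\) just after the corresponding step.
That variable, as a function of the final \(\theta\), has first derivative at most \(1\) and second derivative at most \(Ck\).
So Lemma~\ref{lem:product} applies to \(b_a\).

By \eqref{eq:family} and \eqref{eq:run}, \(\partial_sY_a\) is the product of the initial \(u\), of all but at most \(l+1\) of the \(A_j\), and of at most \(2(l+1)\) bounded factors.
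So Lemma~\ref{lem:product} applies again.
\end{proof}

The same proof gives the first part of Lemma~\ref{lem:distort}.
If \(g\) is smooth then Stokes' theorem gives
\[
D_{\Omega_a,b_a}(g)=\int_{\Omega_a}b_a\,\partial_sY_a\,\partial_yg\;ds\wedge d\theta,
\]
where \(\partial_y\) is taken at fixed \(\theta\).
So the second part follows from Lemma~\ref{lem:leaves} and \eqref{eq:Z}.

\subsection{Sides}
The boundary of \(\Omega_a\) consists of arcs of the leaves \(s=0,1\) and of \emph{sides}, which are traced out by the end points of the leaves.
Each side is \emph{born} at some time \(j\le k\), on one of a bounded number of smooth curves \(\Gamma\), approached from a specified side.
For \(j=0\) these are the two ends \(\theta=\theta_\pm\) of the band.
If step \(j\) is a collision they are the curves in \(S_0\cup S_{-1}\), and if it is a shift they are the curves in \(S_0\).
For a side born at time \(j\) we write \(a=a'a''\), where \(a'\) records the first \(j\) steps and \(a''\) the remaining ones.

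\begin{lemma}\label{lem:sides}
Fix \(j\), \(\Gamma\) and \(a''\).
Each \(a'\) gives a bounded number of sides born on \(\Gamma\).
As \(a'\) varies, these sides are disjoint arcs of a bounded number of curves.
These curves are unstable or horizontal, except that \(\theta\) is constant on them if \(j=0\) and there has been no collision.
Every side \(\gamma\) satisfies \(m(|\gamma|)\le C2^{\beta k}m(t)\).
\end{lemma}

\begin{proof}
If \(j\ge1\) then \(\Gamma\) is increasing.
By (B1) the points of \(\Gamma\) with future \(a''\) form an arc, and its image is a single curve of the stated type (Lemma~\ref{lem:invariant}).
The preimages of \(\Gamma\) are horizontal, or decreasing with \(d\varphi/dy<-1\).
By (B1) again, the points with past \(a'\) form an arc.
Along the preimage of this arc at time zero both \(\theta\) and \(s\) are monotone, so the points which come from the band also form an arc.
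Different pasts give disjoint arcs, because the steps are injective and the band is embedded.

If \(j=0\), the first collision cuts \(\Gamma\) into a bounded number of arcs, since \(\Gamma\) crosses each smooth curve of \(S_1\) at most once.
After that we argue as above.

In all cases the preimage of a side at time zero is uniformly transversal to the leaves, and so has length at most \(Ct\).
The last statement follows from \eqref{eq:modulus}.
\end{proof}

Along a side, let \(z\) denote the slope of the leaves and \(z^\gamma\) the slope of the side itself.
Let \(A^\gamma\) be the factor \eqref{eq:A} computed with \(z^\gamma\), with \(A^\gamma=0\) if \(\theta\) is constant on the side.
At a collision, \eqref{eq:A} gives
\begin{equation}\label{eq:angle}
z_1^\gamma-z_1=\tfrac12(A^\gamma-A)=A^\gamma B\,(z^\gamma-z).
\end{equation}
The last expression is only used when \(\theta\) is not constant on the side.

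\begin{lemma}\label{lem:sideBV}
Along a side of \(\Omega_a\), \(\norm{b_a}_{\BV}\preceq w_{a'}w_{a''}\).
If \(a''\) includes a collision then \(\norm{z^\gamma-z}_{\BV}\preceq w_{a''}\).
\end{lemma}

\begin{proof}
At each time the preimage of the side is a monotone curve of bounded length, so the position has bounded variation.
At time zero the slope of the leaves has bounded variation along this curve, because \(\theta\) and \(s\) are monotone.
By \eqref{eq:contract}, each collision adds at most a constant to the variation of \(\log z\).
After the birth of the side, \(z^\gamma\) is constant or is the slope of an unstable curve.
Thus every factor which appears in \(b_a\), in \eqref{eq:run} or in \eqref{eq:angle} has variation at most \(C(k+1)\).

The first bound now follows from Lemma~\ref{lem:product}, since \(w_a\le w_{a'}w_{a''}\).
For the second, \(|z^\gamma-z|\le1\) after the first collision of \(a''\).
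Each later collision multiplies it by \(A^\gamma B\).
The factors \(A^\gamma\) provide the weight \(w_{a''}\), while by \eqref{eq:run} the factors \(B\) contribute at most \(C^{l+1}\).
Lemma~\ref{lem:product} applies once more.
\end{proof}

\subsection{One step}
We now prove the third part of Lemma~\ref{lem:distort}.
Fix a cylinder of \(\omega\), with region \(\Omega\) and function \(b\).
We call a side \emph{new} if it is born at the additional step and \emph{old} otherwise.

Suppose first that the step is a collision.
It cuts \(\Omega\) into pieces, with images \(\Omega_e\) indexed by the cells.
By \eqref{eq:family}, in the coordinates \((\theta_1,s)\) the form \(b\,d\theta\) becomes
\[
b_1\,d\theta_1+\Psi\,ds,\qquad b_1=A\cdot b\circ H,\qquad\Psi=2u_1\cdot b\circ H.
\]
The image of \(\partial\Omega\) is the union of the \(\partial\Omega_e\) without the new sides.
Changing variables in the definition of \(D_{\Omega,b}\), we obtain
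\begin{multline}\label{eq:collision}
D_{\Omega,b}(g\circ T)-\sum_eD_{\Omega_e,b_1}(g)\\
=\sum_e\Big(-\int_{\text{new}}g\,b_1\,d\theta_1+\int_{\text{old}}g\,\Psi\,ds-\int_{\Omega_e}g\,\partial_{\theta_1}\Psi\;d\theta_1\wedge ds\Big).
\end{multline}
Along an old side \(d\theta=A^\gamma d\theta_1\), while \(d\theta=A\,d\theta_1+2u_1\,ds\) by \eqref{eq:family}.
Hence, on such a side,
\begin{equation}\label{eq:old}
\Psi\,ds=2\,(b\circ H)\,(z_1^\gamma-z_1)\,d\theta_1.
\end{equation}

Suppose instead that the step is a shift, and let \(\Omega'\) be the part of \(\Omega\) which is not discarded.
Then the Leibniz rule gives
\begin{equation}\label{eq:shift}
D_{\Omega,b}(\psi\,U_vg)-D_{\Omega',\psi b}(g)=-\int_{\text{new}}g\,\psi\,b\,d\theta+\int_{\Omega'}g\,b\,u\,\partial_y\psi\;ds\wedge d\theta,
\end{equation}
where on the right \(g\) is evaluated at the translated point.

We sum \eqref{eq:collision} or \eqref{eq:shift} over the cylinders of \(\omega\), and index the terms by the cylinders \(a\) of \(\omega'\).
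In the two-dimensional integrals, the density multiplying \(g\) has \(\BV\) norm \(\preceq t\,w_a^2\) along each leaf, by Lemma~\ref{lem:leaves}.
By \eqref{eq:parts} and \eqref{eq:Z}, these terms add up to \(\preceq t\rho_1^{2n}|g|_w\).

The other terms are integrals over sides which are unstable or horizontal.
By Lemma~\ref{lem:sideBV} and \eqref{eq:old}, their densities with respect to \(d\theta\) have \(\BV\) norm \(\preceq w_{a'}w_{a''}^2\), where \(w_{a''}=1\) for a new side.
Fix \(j\), \(\Gamma\) and \(a''\).
Lemma~\ref{lem:sides} allows us to apply \eqref{eq:CS} to the sum over \(a'\), which is therefore
\[
\preceq2^{\beta k}\,m(t)\,w_{a''}^2\Big(\sum_{a'}w_{a'}^2\Big)^{1/2}\norm{g}_s.
\]
Let \(n'\) and \(n''\) be the numbers of collisions in \(a'\) and \(a''\), so that \(n'+n''\ge n\).
By \eqref{eq:Z}, the sum over \(a''\) is
\[
\preceq2^{\beta k}\,m(t)\,\rho_1^{n'+2n''}\norm{g}_s\le2^{\beta k}\,m(t)\,\rho_1^n\,\norm{g}_s.
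\]
There are at most \(C(k+1)\) choices of \(j\) and \(\Gamma\).
This completes the proof of Lemma~\ref{lem:distort}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Long segments}\label{sec:long}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Lemma~\ref{lem:long}, using only the material which precedes its statement.
Fix \(\epsilon>0\), and let \(\delta_0>0\) be a small number to be chosen below.
We divide \(M\) into the \emph{central strip} \(\mathbb{H}=\{\cos\varphi>\delta_0\}\) and the \emph{thin strips}, which are the components of
\[
\big\{\delta_0e^{-\epsilon(i+1)}<\cos\varphi<\delta_0e^{-\epsilon i}\big\},\qquad i\ge0.
\]
A \emph{refined \(n\)-cylinder} \(\alpha\) is a non-empty subset of an \(n\)-cylinder obtained by prescribing the strip of \(T^jx\) for \(1\le j\le n\).
Refined cylinders have the connectedness properties in (B1).
In this section \(w_\alpha=\sup_\alpha|DT^n|^{-1}\).

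\begin{lemma}\label{lem:refined}
Cylinders are connected. For every refined \(n\)-cylinder \(\alpha\),
\begin{enumerate}
\item \(\sup_\alpha|DT^n|\le Ce^{\epsilon n}\inf_\alpha|DT^n|\), where \(C\) may depend on \(\delta_0\);
\item \(\alpha\cap\mathbb{H}\) is connected and, if \(L\) is the length of its projection to the \(y\)-axis, then \(\diam(\alpha\cap\mathbb{H})\le C(L+\lambda^n)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(E,F\) be connected open sets such that increasing curves meet \(E\), and decreasing curves meet \(F\), in connected sets.
We claim that \(E\cap F\) is connected.
Take \(x,x'\in E\cap F\).
By symmetry we may suppose that \(x\le x'\) coordinatewise, so that the rectangle they span lies in \(E\).
The set \(F\) is closed under coordinatewise maximum and minimum.
So \(w\mapsto\min(\max(w,x),x')\) turns a path in \(F\) from \(x\) to \(x'\) into a path in \(E\cap F\).
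This proves the claim, and all the connectedness statements follow from (B1) by induction on \(n\).

The segment joining two points of \(T^j\alpha\) is increasing or decreasing.
In the first case it is expanded for \(n-j\) steps without being cut, and in the second case the same happens for \(j\) steps backwards.
Hence \(\diam T^j\alpha\le C\lambda^{\min(j,n-j)}\).
By \eqref{eq:contract}, the differences between the positions, and between the slopes, along two orbits in \(\alpha\) have bounded sum.
So the products of the denominators in \eqref{eq:A} have bounded ratio.
The same is true for the numerators, except for a factor \(e^\epsilon\) at each visit to a thin strip.
This proves the first statement.

The boundary of \(\alpha\cap\mathbb{H}\) lies in finitely many curves on which \(|d\varphi/dy|\le C\), and its vertical slices are intervals of length at most \(C\lambda^n\).
Being connected, it is the region between two graphs with uniformly bounded Lipschitz constants.
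This proves the second statement.
\end{proof}

Suppose that \(\rho_0>\Lambda_\infty\) and fix \(q\in(\Lambda_\infty,\rho_0)\).
The weight of a concatenation is at most a constant times the product of the weights.
Let \(C_0\) account for this constant, squared, and for the deck translations.
We make three choices in turn.
First, we choose \(N\) so large that
\[
C_0\,KN\,\big\||DT^N|^{-1}\big\|_{L^\infty}^2\le\tfrac12q^{2N}.
\]
Second, we take \(\delta\) from (B3).
Third, we choose \(\delta_0\) so small that the sum of \(C_0w_\alpha^2\), over all refined \(N\)-cylinders which visit a thin strip, is at most \(\frac12q^{2N}\).
This is possible since \(|A|\le C\cos\varphi_1\), and the sum of \(\sup\cos^2\varphi\) over the thin strips tends to zero with \(\delta_0\).
Observe that each \(N\)-cylinder contains at most one refined cylinder which avoids the thin strips.

Let \(V_y\) be the vertical segment in \(\mathbb{H}\) over \(y\).
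We consider four sums of \(w_\alpha^2\) over refined \(kN\)-cylinders:
\begin{itemize}
\item \(R_k\) is the sum over all \(\alpha\);
\item \(X_k\) is the sum over those with \(\diam(\alpha\cap\mathbb{H})\ge\delta\);
\item \(Q_k(y)\) is the sum over those which meet \(V_y\);
\item \(L_k(y)\) is the sum over those with \(|T^{kN}(\alpha\cap V_y)|\ge\delta\).
\end{itemize}
These are finite, and for large \(k\) they satisfy
\begin{equation}\label{eq:three}
\begin{gathered}
R_{k+1}\le q^{2N}R_k+C_NX_k,\qquad Q_{k+1}(y)\le q^{2N}Q_k(y)+C_NL_k(y),\\
X_k\le C\delta^{-1}\int Q_k(y)\,dy.
\end{gathered}
\end{equation}
For the first inequality we add a block of \(N\) steps before \(\alpha\).
If the block avoids the thin strips then its image meets \(\alpha\cap\mathbb{H}\).
When this set has diameter less than \(\delta\) there are at most \(KN\) such blocks, so by our choices all the blocks together contribute a factor at most \(q^{2N}\).
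For the second inequality we add a block after \(\alpha\), and argue in the same way with the curve \(T^{kN}(\alpha\cap V_y)\).
The third follows from the second part of Lemma~\ref{lem:refined}.

Let \(r\in(q,\rho_0)\).
If \(\int L_k\,dy=O(r^{2kN})\), then by \eqref{eq:three} the same bound holds in turn for \(\int Q_k\,dy\), for \(X_k\) and for \(R_k\).
This is impossible, since \(Z^0_{kN}\le CR_k\).
So \(\int L_k\,dy\ge r^{2kN}\) for infinitely many \(k\).

For such \(k\), let \(n=kN\) and let \(\cJ_n(y)\) consist of the segments \(J=\alpha\cap V_y\) counted in \(L_k(y)\).
By the first part of Lemma~\ref{lem:refined}, \(|J|\ge C^{-1}\delta e^{-\epsilon n}w_\alpha\).
Hence
\[
\int\sum_{J\in\cJ_n(y)}|J|^2\,dy\ge C^{-2}\delta^2e^{-2\epsilon n}r^{2n}.
\]
Taking \(r\) close to \(\rho_0\), we obtain Lemma~\ref{lem:long} with \(3\epsilon\) in place of \(\epsilon\) and \(\min(\delta,\delta_0)\) in place of \(\delta\).

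%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
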